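\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssym b,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\one{\mathbf 1}

\begin{document}

\title{On complete arcs in Steiner systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An {\em arc} in a Steiner system is a set of points with no three on a line, and it is {\em complete} if no point can be added to it. We prove that every Steiner system with $n$ points and lines of size $k$, where $3\le k<n$, has a complete arc of size at most
\[ (1+o(1))\sqrt{\frac{n\log (nk)}{k-2}} .\]
For each fixed $k$ this is best possible, including the constant. In particular, every projective plane of order $q$ has a complete arc of size at most $(1+o(1))\sqrt{3q\log q}$. This improves the bound $\sqrt q(\log q)^{O(1)}$ of Kim and Vu to the conjectured upper bound.

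The same method shows that among any $Cs^2$ points in the real plane there are $s$ on a line or $s$ in general position. This determines the order of magnitude in a Ramsey problem of Gowers and proves a conjecture of Payne and Wood.
\end{abstract}

\maketitle

\section{Introduction}

A hypergraph is {\em linear} if any two vertices lie in at most one edge. We call its vertices {\em points} and its edges {\em lines}, and assume that each line has at least three points. A {\em Steiner $(n,k,2)$-system} has $n$ points and lines of size $k$, with every two points on exactly one line. An {\em arc} is a set with at most two points on each line, that is, an independent set in the $3$-graph of collinear triples. A set $A$ {\em covers} its own points and the points of every line that meets $A$ at least twice. An arc is {\em complete} if it covers all points, so the complete arcs are the maximal independent sets.

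Large arcs are well understood up to constant factors. Phelps and R\"odl~\cite{PR} found arcs of size $\Omega(\sqrt{n\log n})$ in every Steiner triple system. The theorem of Kostochka, Mubayi and Verstra\"ete~\cite{KMV} on hypergraphs of bounded codegree gives arcs of size $\Omega(\sqrt{(n/k)\log n})$ in every Steiner $(n,k,2)$-system with $k<n$. Two geometric sources of these questions are named in~\cite{KMV}: complete arcs in projective geometry, and point sets in the real plane. In each of them there is a basic problem that such theorems do not reach. In the first, one wants an independent set of this size to be {\em maximal}. In the second, the lines have very different lengths, and the maximum codegree says little. We treat both problems with one random process.

\subsection{Main Theorem}

The problem of finding the smallest complete arc in a projective plane of order $q$ goes back to Segre and his school in the 1950s; see~\cite{KV} for its history. Counting covered points gives the lower bound $\sqrt{2q}$ of Lunelli and Sce. Sz\H{o}nyi~\cite{Sz} used cubic curves to construct complete arcs of size $O(q^{3/4})$ in suitable Galois planes. Kim and Vu~\cite{KV} then proved, by the semi-random method and polynomial concentration, that every plane of large order has a complete arc of size at most $\sqrt q(\log q)^c$, with $c=300$. This is the best previous bound that we know of.

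Experiments of Fisher, reported in~\cite{KV}, pointed to the value $\sqrt{3q\log q}$. Bartoli, Davydov, Faina, Kreshchuk, Marcugini and Pambianco~\cite{BDF} derived an upper bound asymptotic to this value for $PG(2,q)$ from an unproved probabilistic hypothesis, and conjectured that it holds. We prove the asymptotic bound for all planes, and in fact for all Steiner systems.

\begin{theorem}\label{main}
Every Steiner $(n,k,2)$-system with $3\le k<n$ has a complete arc of size at most
\[ \sqrt{\frac{n}{k-2}}\Bigl(\sqrt{\log (n(k-2))}+1+o(1)\Bigr),\]
where $o(1)\to0$ as $n\to\infty$, uniformly in $k$.
\end{theorem}

The points and lines of $PG(d,q)$ form a Steiner system with $k=q+1$ and $n(k-2)=q^{d+1}-1$. Its arcs are usually called {\em caps} when $d\ge3$.

\begin{corollary}\label{planes}
Every projective plane of order $q$ has a complete arc of size at most
\[ \sqrt{3q\log q}+(1+o(1))\sqrt q .\]
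For $d\ge 3$ and $q\to\infty$, the space $PG(d,q)$ has a complete cap of size at most $(1+o(1))q^{(d-1)/2}\sqrt{(d+1)\log q}$.
\end{corollary}

The first bound asymptotically matches the bound of Nagy~\cite{N} for sets that cover the plane and are not required to be arcs. The second improves the general bound $O(q^{(d-1)/2}(\log q)^{300})$ of~\cite{BFMP}. For special $d$ or $q$, algebraic constructions give smaller caps; see for instance~\cite{CCMP}.

Theorem~\ref{main} is asymptotically sharp for each fixed line size.

\begin{theorem}\label{sharp}
Fix $k\ge3$ and $0<\eps<1$. For infinitely many $n$, there is a Steiner $(n,k,2)$-system in which every set that covers all points has size more than $(1-\eps)\sqrt{n\log n/(k-2)}$.
\end{theorem}

We build the arc by a greedy process in which each surviving point gains weight to compensate for its risk of being covered. Such weights go back to Johansson's work on coloring (see~\cite{MR}). They were used for hypergraphs by Frieze and Mubayi~\cite{FM}, and more recently for random independent sets by Martinsson and Steiner~\cite{MS}; see~\cite{DLMVY,YZ} for related work on uncrowded and triangle-free hypergraphs. Those arguments show that a large independent set exists. For maximality we have to follow the process essentially to its end, in a hypergraph that is full of short cycles. A product inequality for the weights, Lemma~\ref{product}, makes this possible.

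\subsection{Points in general position}

A set in $\mathbb R^2$ is in {\em general position} if no three of its points are collinear. Gowers~\cite{G} asked for the least number $GP(s)$ such that any $GP(s)$ points include $s$ collinear points or $s$ points in general position. A square grid shows that $GP(s)=\Omega(s^2)$. Payne and Wood~\cite{PW} proved $GP(s)=O(s^2\log s)$ and conjectured that the logarithm can be removed. Hajnal and Szemer\'edi~\cite{HS} saved a factor of $\log\log s$. We prove the conjecture.

\begin{theorem}\label{gp}
There is $c>0$ such that every set of $n$ points in $\mathbb R^2$ with at most $\sqrt n$ on a line has a subset of size at least $c\sqrt n$ in general position. Consequently
\[ GP(s)=\Theta(s^2).\]
\end{theorem}

\subsection{Organization}

Section 2 collects the tail bounds. Section 3 contains the construction for Theorem~\ref{sharp}. Section 4 is an informal outline of the main argument. The process is defined in Section 5, its local weights are bounded in Section 6, and Theorem~\ref{main} is proved in Section 7. Theorem~\ref{gp} is proved in Section 8, which depends only on Section 5. Section 9 lists what remains open.

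\subsection{Notation}

The set of points is $V$. For distinct points $x,y$, let $\ell_{xy}$ be the line through them and let $\langle x,y\rangle=\ell_{xy}\setminus\{x,y\}$. Both are empty if there is no such line. A {\em triangle} consists of three points that are pairwise collinear but not all on one line. For a function $w$ on $V$, we write $w(X)=\sum_{x\in X}w(x)$. Logarithms are natural. Outside Section 3, all implicit constants are absolute, and $n$ is assumed to be large.

\section{Chernoff-type bounds}

The first part of the next lemma is the continuous-time form of Freedman's inequality~\cite{Fr} (see~\cite{vdG}). The second is a case of Finner's inequality~\cite{Fi}.

\begin{lemma}\label{tails}
\
\begin{itemize}
\item[1.] Let $(M_t)_{0\le t\le T}$ be a right-continuous martingale with $M_0=0$, jumps of absolute value at most $\beta$, and predictable quadratic variation at most $v$. Then for $\lambda>0$,
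\[ P\Bigl(\sup_t|M_t|\ge\lambda\Bigr)\le2\exp\Bigl(-\frac{\lambda^2}{2(v+\beta\lambda)}\Bigr).\]
\item[2.] Let events $E_1,\dots,E_m$ be determined by independent random variables, each of which affects at most $b$ of the events. Then $P(\bigcap_i E_i)\le\prod_i P(E_i)^{1/b}$.
\end{itemize}
\end{lemma}

\subsection{A technical lemma}

We also need a version of the sunflower argument of Erd\H{o}s and Tetali~\cite{ET} that does not assume independence.

\begin{lemma}\label{sunflower}
Let $\cF$ be a family of $d$-subsets of an $n$-set $V$, where $1\le d\le3$, and let $0<\pi\le1$. Suppose that every set $Y$ with $0\le |Y|<d$ lies in at most $\eta\pi^{|Y|-d}$ members of $\cF$. Let $(\xi_v)_{v\in V}$ be random variables in $[0,1]$ such that $E\prod_{v\in X}\xi_v\le2\pi^{|X|}$ whenever $|X|\le300$. Then $Z=\sum_{e\in\cF}\prod_{v\in e}\xi_v$ satisfies
\[ P(Z\ge10^7)=O(n^5\eta^{100}).\]
\end{lemma}

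\begin{proof}
Given $\xi$, form a set $Q$ by taking each $v$ independently with probability $\xi_v$. Let $Z'$ count the members of $\cF$ inside $Q$. If $Z'>6\cdot10^6$, then by the Erd\H{o}s--Rado lemma~\cite{ER} some $100$ of these members form a sunflower: they contain a common set $Y$ with $|Y|<d$, and are otherwise disjoint. For a given $Y$, the expected number of such sunflowers is at most $2\eta^{100}$. Hence $P(Z'>6\cdot10^6)=O(n^2\eta^{100})$. Since
\[ Z=E(Z'\mid\xi)\le6\cdot10^6+n^3P(Z'>6\cdot10^6\mid\xi),\]
Markov's inequality finishes the proof.
\end{proof}

\section{Steiner systems with no small complete arcs}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Fix an integer $d\ge4/\eps$, and let $b\to\infty$ through the primes congruent to $1$ modulo $k(k-1)$. By Wilson's theorem~\cite{W}, there is a Steiner $(b,k,2)$-system for all large such $b$. Put $n=b^d$. On each affine line $B$ of $\mathbb F_b^d$, place a copy of this system using an independent, uniformly random bijection. The union is a Steiner $(n,k,2)$-system.

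Let $m=\lfloor(1-\eps)\sqrt{n\log n/(k-2)}\rfloor$ and fix a set $A$ of $m$ points. Write $j_B=|A\cap B|$, so that $\sum_B\binom{j_B}2=\binom m2$. The affine lines with $j_B>b^{2/3}$ contain $O(m^2b^{-1/3})=o(n)$ points in total. Let $X$ consist of the points that are neither on these lines nor in $A$. Then $|X|=(1-o(1))n$.

For $x\in X$ and $B\ni x$, the lines through $x$ inside $B$ split $B\setminus\{x\}$ randomly into classes of size $k-1$. The points of $A\cap B$ fall into different classes with probability
\[ \prod_{i=0}^{j_B-1}\Bigl(1-\frac{i(k-2)}{b-1-i}\Bigr)\ge\exp\Bigl(-(1+o(1))\frac{k-2}{b}\binom{j_B}2\Bigr).\]
The probability $q_x$ that $A$ fails to cover $x$ is the product of these probabilities over $B\ni x$. By convexity,
\[ \sum_{x\in X}q_x\ge|X|\exp\Bigl(-(1+o(1))\frac{(k-2)m^2}{2n}\Bigr)\ge n^{1/2+\eps/2-o(1)}.\]
Each bijection affects at most $b\le n^{\eps/4}$ points. By Lemma~\ref{tails}.2, the set $A$ covers $X$ with probability at most
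\[ \exp\Bigl(-\frac1b\sum_{x\in X}q_x\Bigr)\le\exp\bigl(-n^{1/2+\eps/4-o(1)}\bigr).\]
There are at most $\exp(n^{1/2+o(1)})$ choices of $A$. Thus with positive probability no set of $m$ points, and hence no smaller set, covers all points.
\end{proof}

\section{Sketch Proof of Theorem \ref{main}}

We describe the argument for a plane of order $q$. Nothing in this section is used later.

\subsection{Step 1 : Random weights}
Each point starts with weight about $q^{-3/2}$ and joins the arc at a rate equal to its weight. Covered points lose their weight. Let $h(x)$ be the rate at which other selections cover $x$. We let the weight of $x$ grow at relative rate $h(x)$. The total weight then stays near $\sqrt q$, so at time $t$ the arc has about $t\sqrt q$ points.

\subsection{Step 2 : Local weights}
Products of weights are almost supermartingales as long as no two points have a large common risk of being covered. In turn, bounds on these products show that all common risks stay small. This controls the jumps of every quantity that we follow.

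\subsection{Step 3 : The main phase}
The drift of $h(x)$ is close to a quadratic form in the weights, which stays close to $1$. Hence $h(x)\approx t$, and an uncovered point has weight about $q^{-3/2}e^{t^2/2}$. Growth cancels the expected loss, so errors are not amplified.

\subsection{Step 4 : The final phase}
Shortly before time $\sqrt{3\log q}$, these estimates can no longer be guaranteed at all points, but there are few exceptions. At that time the remaining uncovered points have weight about $1$, so there are only about $\sqrt q$ of them. Any completion of the arc will now do.

\section{An inequality on random weights}

Fix a linear hypergraph and numbers $p,T>0$. At each time $t\in[0,T]$ we have an arc $A$, the set $S$ of points that it does not cover, and weights $w(x)\ge0$ that vanish outside $S$. We add a subscript $t$ when needed. For $x\in S$, put
\[ N(x)=\bigcup_{a\in A}\langle x,a\rangle,\qquad N[x]=N(x)\cup\{x\},\qquad h(x)=w(N(x)).\]
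Adding $b\in S$ to $A$ removes exactly the points of $N[b]$ from $S$. For $x,y\in S$, we have $y\in N(x)$ if and only if $x\in N(y)$.

Initially $A=\emptyset$ and all weights equal $p$. The process follows three rules.
\begin{itemize}
\item[1.] Each point $b$ is {\em selected} at rate $w(b)$. It is then added to $A$, and the weights on $N[b]$ become zero.
\item[2.] Between selections, $\frac{d}{dt}w(x)=h(x)w(x)$ for $x\in S$.
\item[3.] Some points are {\em discarded}. A discarded point has weight zero from then on, but stays in $S$ until it is covered.
\end{itemize}
We specify the discarding rule in each application, and it will keep the weights bounded. There are at most $|V|$ selections and discards in total, and we take the process to be right-continuous.

Let $F$ be a function of the state and the time. Write $\dot F$ for its derivative between selections, and $\Delta_bF$ for its change when $b$ is selected, before any resulting discards. Its {\em drift} is $\cL F=\dot F+\sum_bw(b)\Delta_bF$. Then
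\begin{equation}\label{decomp}
F_t=F_0+\int_0^t\cL F\,ds+M_t-\Lambda_t .
\end{equation}
Here $\Lambda_t$ is the total decrease of $F$ caused by discards, and it is nondecreasing for every $F$ that we use. The term $M_t$ is the sum of the jumps $\Delta_bF$ so far, minus $\int_0^t\sum_bw(b)\Delta_bF\,ds$. It is a martingale with predictable quadratic variation $\int_0^t\sum_bw(b)(\Delta_bF)^2ds$. For example,
\begin{equation}\label{wdrift}
\cL w(x)=h(x)w(x)-(h(x)+w(x))w(x)=-w(x)^2 .
\end{equation}
It follows that
\begin{equation}\label{size}
Ew_t(V)\le p|V|\qquad\mbox{and}\qquad E|A_T|=\int_0^TEw_t(V)\,dt\le Tp|V| .
\end{equation}

\begin{lemma}\label{product}
Let $c\ge1$ and $f_t(v)=\one[v\in A_t]+(c+T-t)w_t(v)$. Let $X\subseteq V$, let $\sigma\le T$ be a stopping time, and let $\gamma\ge0$ be a deterministic continuous function. Suppose that at all times $t<\sigma$,
\[ w(x)\le\gamma(t)\qquad\mbox{and}\qquad w(N(x)\cap N(y))\le\gamma(t)\]
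for all $x\in X$ and $y\in X\setminus\{x\}$ of positive weight. Then
\[ E\prod_{v\in X}f_\sigma(v)\le\bigl((c+T)p\bigr)^{|X|}\exp\Bigl(|X|^2\int_0^T\gamma(t)\,dt\Bigr).\]
This holds even if $f_\sigma$ is evaluated before the discards made at time $\sigma$.
\end{lemma}

\begin{proof}
Let $F=\prod_{v\in X}f(v)$. Once $F$ is zero it stays zero. Suppose that $F>0$ and $t<\sigma$, and put $X'=X\setminus A$. All points of $X'$ have positive weight, and
\[ \dot F=F\sum_{x\in X'}\Bigl(h(x)-\frac1{c+T-t}\Bigr).\]
Selecting $x\in X'$ changes $F$ to at most $F/f(x)$, so $w(x)\Delta_xF\le F/(c+T-t)$. Selecting a point of $\bigl(\bigcup_{x\in X'}N(x)\bigr)\setminus X'$ changes $F$ to zero. By inclusion--exclusion, this set has weight at least
\[ \sum_{x\in X'}h(x)-\binom{|X|}2\gamma-|X|\gamma\ge\sum_{x\in X'}h(x)-|X|^2\gamma .\]
Other selections leave $F$ unchanged. Thus $\cL F\le|X|^2\gamma F$, and $F_t\exp(-|X|^2\int_0^t\gamma)$ has nonpositive drift before $\sigma$. Apply~(\ref{decomp}) to this bounded quantity and use optional stopping. The discards at time $\sigma$ enter only through $\Lambda$, so they may be omitted.
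\end{proof}

\section{Weights of lines and neighborhoods}

In this section and the next, fix a Steiner $(n,k,2)$-system with $3\le k<n$. Set
\[ T=\sqrt{\log(n(k-2))},\qquad p=e^{-T^2/2},\qquad R=np=\sqrt{\frac n{k-2}} .\]
A point outside a given line lies on at least $k$ lines, so $n\ge k(k-1)+1$. Hence
\begin{equation}\label{basic}
T^2=\Theta(\log n),\qquad kp\le3n^{-1/4},\qquad nkp^2\le3 .
\end{equation}
Let $u(t)=pe^{t^2/2}$, so that $u(T)=1$. Define $t_1$ by $u(t_1)=T^{-20}$, and put
\[ \delta=T-t_1=O\Bigl(\frac{\log T}{T}\Bigr),\qquad \omega(t)=\max\{u(t),n^{-1/20}\}.\]
Then $\omega\le T^{-20}$ on $[0,t_1]$ and $\omega\le1$ on $[t_1,T]$, so $\int_0^T\omega=o(1)$.

We discard a point $x$ of positive weight as soon as $h(x)\ge t+\eps(t)$, where
\[ \eps(t)=\begin{cases}T^{-2}&\mbox{if }t\le t_1,\\ T^{9/10}&\mbox{if }t>t_1.\end{cases}\]
Since $\int_0^T\eps(t)\,dt=o(1)$, every point of positive weight satisfies
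\begin{equation}\label{caps}
h(x)\le2T\qquad\mbox{and}\qquad w(x)\le2u(t)\le2\omega(t).
\end{equation}

Let $K=2\cdot10^7$. Let $\sigma$ be the first time at which one of the inequalities
\begin{equation}\label{local}
w(\ell)<K\omega(t),\qquad w\bigl((N(x)\cap N(y))\setminus\ell_{xy}\bigr)<K\omega(t)
\end{equation}
fails for a line $\ell$ or for distinct $x,y\in S$. If there is no such time, put $\sigma=\infty$.

\begin{lemma}\label{sparse}
$P(\sigma\le T)=O(n^{-3})$.
\end{lemma}

\begin{proof}
At time $\min\{\sigma,T\}$, define
\[ \xi_v=\one[v\in A]+\frac{w(v)}{2\omega}.\]
By~(\ref{caps}), $\xi_v\in[0,1]$. Apply Lemma~\ref{product} with $c=n^{1/20}$ and $\gamma=2K\omega$. We have $\xi_v\le f(v)$ and $\int_0^T\gamma=o(1)$. So with $\pi=2n^{1/20}p$,
\[ E\prod_{v\in X}\xi_v\le2\pi^{|X|}\qquad\mbox{for }|X|\le300 .\]
By~(\ref{basic}), $k\pi=O(n^{-1/5})$ and $nk^2\pi^3=O(n^{-1/10})$.

For a line $\ell$, let $\cF$ consist of its $k$ singletons. In the notation of Lemma~\ref{sunflower}, $w(\ell)\le2\omega Z$.

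For distinct points $x,y$, let $\cF$ consist of the triples $\{z,a,a'\}$ with
\[ z\notin\ell_{xy},\qquad a\in\langle x,z\rangle,\qquad a'\in\langle y,z\rangle .\]
There are at most $nk^2$ such triples. A given point lies in at most $k^2$ of them in each of the three roles. A given pair lies in at most $6k$ of them: if one of its points is $z$, there are at most $k$ choices for the third point, while $a$ and $a'$ determine $z$ as the intersection of the distinct lines $\ell_{xa}$ and $\ell_{ya'}$. If $x,y\in S$, then each $z$ of positive weight in $(N(x)\cap N(y))\setminus\ell_{xy}$ belongs to a triple with $a,a'\in A$, and different $z$ give different triples. So this set has weight at most $2\omega Z$.

In both cases Lemma~\ref{sunflower} applies with $\eta=O(n^{-1/10})$, and gives $P(Z\ge10^7)=O(n^{-5})$. If $\sigma\le T$, then $Z\ge10^7$ for one of these $O(n^2)$ families.
\end{proof}

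To follow $h(x)$ we need one more variable. For $x\in S$, let
\[ g(x)=\sum w(y)w(z),\]
summed over the ordered pairs of distinct points $y,z\ne x$ such that $\ell_{yz}$ contains $x$ and no point of $A$. Initially $h(x)=0$ and $g(x)=(n-1)(k-2)p^2=1-1/n$. For $b\ne x$ of positive weight, set
\begin{align*}
\Delta_bh(x)&=\one[b\notin N(x)]\,w(\langle x,b\rangle)-w(N(x)\cap N[b]),\\
\Delta_bg(x)&=-\sum\nolimits^{*}w(y)w(z),
\end{align*}
where $\sum^*$ runs over the nonzero terms of $g(x)$ with $b\in N(y)\cup N(z)\cup\ell_{yz}$. Set $\Delta_xh(x)=\Delta_xg(x)=0$. These are the true changes for every selection that leaves $x$ uncovered. We use them for all $b$ to define the drifts and martingales of $h(x)$ and $g(x)$. Then~(\ref{decomp}) is valid as long as $x\in S$.

\begin{lemma}\label{drifts}
Suppose that $t<\sigma$ and $w(x)>0$. Then, for all $b$ of positive weight,
\begin{gather*}
\cL h(x)=g(x)+O(T\omega),\qquad \cL g(x)=O(\omega g(x)),\\
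|\Delta_bh(x)|=O(\omega),\qquad |\Delta_bg(x)|=O(T\omega).
\end{gather*}
Moreover,
\begin{align*}
\sum_bw(b)(\Delta_bh(x))^2&=O\bigl(\omega(T^2+g(x))\bigr),\\
\sum_bw(b)(\Delta_bg(x))^2&=O\bigl(T^2\omega g(x)\bigr).
\end{align*}
\end{lemma}

\begin{proof}
By~(\ref{local}), every line has weight $O(\omega)$, and so does $N(y)\cap N(z)$ for distinct $y,z\in S$. This bounds $\Delta_bh(x)$. The sum of $w(b)w(\langle x,b\rangle)$ over $b\notin N[x]$ is $g(x)$. Summing over the points $y\in N(x)$ of positive weight, we obtain
\[ \cL h(x)=\sum_{y}w(y)h(y)+g(x)-\sum_{y}w(y)\bigl(h(y)+w(y)-w(x)\bigr).\]
By~(\ref{caps}), this is $g(x)+O(T\omega)$. The same sums show that $\sum_bw(b)|\Delta_bh(x)|=O(T^2+g(x))$.

A nonzero term $w(y)w(z)$ of $g(x)$ grows at relative rate $h(y)+h(z)$. It is removed at rate
\[ w\bigl((N(y)\cup N(z)\cup\ell_{yz})\setminus\{x\}\bigr)=h(y)+h(z)+O(\omega).\]
This gives the drift of $g(x)$, and also $\sum_bw(b)|\Delta_bg(x)|=O(Tg(x))$. Since $h(b)\le2T$,
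\[ |\Delta_bg(x)|\le2\sum_{y\in N(b)\setminus\{x\}}w(y)w(\langle x,y\rangle)+w(\ell_{xb})^2=O(T\omega).\]
Finally, each sum of squares is at most the largest jump times the corresponding sum of absolute values.
\end{proof}

\section{Proof of Theorem \ref{main}}

By~(\ref{size}), $E|A_T|\le RT$. Every complete arc that contains $A_T$ lies in $A_T\cup S_T$. It is therefore enough to prove
\begin{equation}\label{goal}
E|S_T|\le(1+o(1))R .
\end{equation}

\subsection{The main phase}
For each $x$, run the martingales of $h(x)$ and $g(x)$ on $[0,t_1]$. Stop them when $w(x)$ becomes zero, when $g(x)$ reaches $2$, or at time $\sigma$. By Lemma~\ref{drifts}, both have jumps $O(T^{-19})$ and predictable quadratic variation $O(T^{-17})$. By Lemma~\ref{tails}.1, each reaches $T^{-5}$ in absolute value with probability $\exp(-\Omega(T^7))\le n^{-5}$.

Let $\cG$ be the event that $\sigma>t_1$ and none of these martingales reaches $T^{-5}$ in absolute value. It is determined at time $t_1$, and $P(\cG)=1-O(n^{-3})$ by Lemma~\ref{sparse}.

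Suppose that $\cG$ holds. Until a point is discarded or some $g(x)$ reaches $2$, equation~(\ref{decomp}) has $\Lambda=0$. Lemma~\ref{drifts} then gives, for all $x\in S$,
\begin{equation}\label{track}
g(x)=1+O(T^{-5})\qquad\mbox{and}\qquad h(x)=t+O(T^{-4}).
\end{equation}
These estimates would still hold at the first such time, before any discard is made, and they exclude both possibilities. So there are no discards in $[0,t_1]$, and~(\ref{track}) holds throughout. Integrating $h(x)$, we get
\begin{equation}\label{equal}
w_{t_1}(x)=(1+o(1))T^{-20}\qquad\mbox{for all }x\in S_{t_1}.
\end{equation}
Together with~(\ref{size}), this gives
\begin{equation}\label{count}
E\bigl(\one_{\cG}|S_{t_1}|\bigr)\le2T^{20}R .
\end{equation}

Define a graph $\Gamma$ on $S_{t_1}$ by joining $x$ and $y$ if $\langle x,y\rangle$ meets $A_{t_1}\cup S_{t_1}$. At time $t_1$, each neighbor of $x$ either lies in $N(x)$ or occurs in a nonzero term of $g(x)$. By~(\ref{track}) and~(\ref{equal}), on $\cG$ the graph $\Gamma$ has maximum degree $O(T^{40})$. All later selections come from $S_{t_1}$. So if a point of positive weight lies in $N(x)$ at a later time, it is a neighbor of $x$ in $\Gamma$.

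\subsection{The final phase}
Condition on a history up to time $t_1$ in which $\cG$ holds. For $x\in S_{t_1}$, restart both martingales from zero and run them on $[t_1,T]$. Stop them when $w(x)$ becomes zero, when $g(x)$ reaches $T^{9/5}$, or at time $\sigma$. We apply Lemma~\ref{drifts} with $\omega\le1$. The martingale of $h(x)$ has jumps $O(1)$ and predictable quadratic variation
\[ O(\delta T^2)=O(T\log T).\]
The martingale of $g(x)$ has jumps $O(T)$ and predictable quadratic variation
\[ O(\delta T^{2+9/5})=O(T^{14/5}\log T).\]
Call $x$ {\em bad} if the first martingale reaches $T^{9/10}/4$ or the second reaches $T^{9/5}/2$ in absolute value. By Lemma~\ref{tails}.1, $x$ is bad with probability at most
\begin{equation}\label{bad}
\exp\bigl(-\Omega(T^{4/5}/\log T)\bigr)\le e^{-\sqrt T}.
\end{equation}

Suppose that $\sigma=\infty$ and that $x$ is not bad. Discards only decrease $g(x)$. So while $x$ is uncovered and its martingales run,
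\[ g(x)\le2+O(\delta T^{9/5})+\tfrac12T^{9/5}<T^{9/5}.\]
The drift of $h(x)$ therefore contributes $O(\delta T^{9/5})=o(T^{9/10})$ in total. By~(\ref{decomp}) and~(\ref{track}),
\begin{equation}\label{late}
|h(x)+\Lambda_t-t|\le\tfrac12T^{9/10},
\end{equation}
where $\Lambda_t\ge0$ is the loss of $h(x)$ through discards. This holds also just before any discards at time $t$. In particular, $x$ is never discarded.

Suppose in addition that $x$ has no bad neighbor in $\Gamma$. We have just shown that only bad points are discarded, so $\Lambda_t=0$ in~(\ref{late}). If $x\in S_T$, then~(\ref{equal}) and~(\ref{late}) give
\[ w_T(x)\ge(1-o(1))\,u(t_1)\exp\Bigl(\frac{T^2-t_1^2}2-\delta T^{9/10}\Bigr)=1-o(1).\]
Let $B$ be the number of bad points. On the event $\cG\cap\{\sigma=\infty\}$ we conclude that
\[ |S_T|\le(1+o(1))w_T(V)+O(T^{40})B .\]
This event fails with probability $O(n^{-3})$, and $|S_T|\le n$ always. By~(\ref{size}), (\ref{count}) and~(\ref{bad}),
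\[ E|S_T|\le(1+o(1))R+O\bigl(T^{60}e^{-\sqrt T}R\bigr)+O(n^{-2}).\]
This proves~(\ref{goal}), and with it Theorem~\ref{main}. \qed

\section{Ramsey numbers and general position}

A planar set may have lines that are too long for an analogue of~(\ref{local}). The next lemma allows long lines, at a cost measured by the number of collinear quadruples.

\begin{lemma}\label{trianglefree}
There is a constant $C$ with the following property. Suppose that a triangle-free linear hypergraph has $m$ points, $m_3$ collinear triples and $m_4$ collinear quadruples. Then for every $0<p\le1/100$ it has an arc of size at least
\[ \frac9{10}\,pm-C\Bigl(\frac{p^3m_3}{\log(1/p)}+p^4m_4\Bigr).\]
\end{lemma}

\begin{proof}
Run the process of Section 5 with $T=1$ and two discarding rules. A point is discarded when its weight reaches $1/10$. All points of a line $\ell$ are discarded as soon as $w(\ell)\ge1$, possibly at time zero.

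If $x$ and $y$ lie on a line $\ell$, then $N(x)\cap N(y)\subseteq\ell$, since there are no triangles. Lemma~\ref{product} with $c=\gamma=1$ therefore gives
\begin{equation}\label{four}
E\prod_{v\in X}f_\tau(v)=O(p^{|X|})
\end{equation}
for every collinear set $X$ of at most four points and every stopping time $\tau\le1$. Note that $f(v)$ is at least $w(v)$ and at least $\one[v\in A]$. We now bound the weight lost under each rule.

The second rule is applied to a line $\ell$ at most once. At that moment all weights are at most $1/10$. So the sum of the products of weights over ordered quadruples of distinct points of $\ell$ is at least
\[ w(\ell)\bigl(w(\ell)-\tfrac1{10}\bigr)\bigl(w(\ell)-\tfrac2{10}\bigr)\bigl(w(\ell)-\tfrac3{10}\bigr)\ge\tfrac12w(\ell).\]
Apply~(\ref{four}) at that moment, or at time $1$ if it never comes. Summing over $\ell$, the expected weight lost under the second rule is $O(p^4m_4)$.

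For the first rule we use entropy, as in Johansson's method. Let $F=w(x)\log(w(x)/p)$, with $F=0$ when $w(x)=0$. Positive weights are at least $p$, so $F\ge0$. Also $F_0=0$, and when $w(x)>0$,
\[ \cL F=h(x)F+h(x)w(x)-(h(x)+w(x))F\le h(x)w(x).\]
If $x$ is discarded under the first rule, then $F$ drops by at least $\frac12w(x)\log(1/p)$. By~(\ref{decomp}), the expected weight lost under this rule is at most
\[ \frac2{\log(1/p)}\int_0^1E\sum_{x\in S}w(x)h(x)\,dt .\]
The inner sum is at most the sum of $f(x)f(y)f(a)$ over ordered collinear triples. By~(\ref{four}), the loss is $O(p^3m_3/\log(1/p))$.

Finally, $\cL w(V)\ge-w(V)/10$ by~(\ref{wdrift}), and $Ew(V)\le pm$. Hence for every $t\le1$, the value $Ew_t(V)$ is at least $\frac9{10}pm$ minus the two expected losses. The lemma follows from the identity in~(\ref{size}).
\end{proof}

It remains to pass to a triangle-free subset. As in~\cite{KMV}, we do this by random sampling and deletion.

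\begin{proof}[Proof of Theorem~\ref{gp}]
Let $V$ be the given set. By decreasing $c$, we may assume that $n$ is large. Write $|\ell|$ for the number of points of $V$ on a line $\ell$ of $\mathbb R^2$. For $j$ a power of two with $2\le j\le\sqrt n$, call $\ell$ a {\em $j$-line} if $j\le|\ell|<2j$. By the Szemer\'edi--Trotter theorem~\cite{ST}, there are $O(n^2/j^3+n/j)=O(n^2/j^3)$ such lines. Summing over the lines with $|\ell|\ge2$, we get
\begin{equation}\label{moments}
\sum_\ell|\ell|^3=O(n^2\log n)\qquad\mbox{and}\qquad\sum_\ell|\ell|^4=O(n^{5/2}).
\end{equation}
Remove every point that, for some $j$, lies on more than $n(\log n)^2/j^2$ of the $j$-lines. The $j$-lines have $O(n^2/j^2)$ incidences, so we remove $O(n/\log n)$ points. Let $V'$ be the remaining set. Sizes of lines are still measured in $V$.

A {\em configuration} consists of three non-collinear points of $V'$, together with one further point of $V'$ on each of the three lines they span. Fix distinct $x,y\in V'$. Consider the points $z$ off the line $xy$ for which $xz$ is a $j$-line and $yz$ is a $j'$-line. Two distinct lines meet at most once, so the number of these points is at most
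\[ \min\Bigl\{\frac{2n(\log n)^2}{j},\ \frac{2n(\log n)^2}{j'},\ \frac{n^2(\log n)^4}{(jj')^2}\Bigr\}=O\Bigl(\frac{n^{4/3}(\log n)^3}{jj'}\Bigr),\]
by taking the geometric mean. For each such $z$, there are at most $4jj'$ choices of the further points on $xz$ and $yz$. By~(\ref{moments}), there are $O(n^2\log n)$ choices of $x$, $y$ and the further point on $xy$. Summing over $j$ and $j'$, there are $O(n^{10/3}(\log n)^6)$ configurations.

Keep each point of $V'$ independently with probability $\theta=n^{-1/2+1/40}$. A configuration has six distinct points, so the expected number that survive is $n^{29/60+o(1)}=o(\theta n)$. Delete a point from each of them, and call the resulting set $Q$. The lines with at least three points of $Q$ form a triangle-free linear hypergraph on $Q$. By~(\ref{moments}), its parameters satisfy
\[ Em=(1-o(1))\theta n,\qquad Em_3=O(\theta^3n^2\log n),\qquad Em_4=O(\theta^4n^{5/2}).\]
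Apply Lemma~\ref{trianglefree} with $p=\eta n^{-1/40}$, where $0<\eta<1$ is a constant, and take expectations. Since $p\theta=\eta/\sqrt n$ and $\log(1/p)\ge\frac1{40}\log n$, the set $V$ has a subset in general position of size at least
\[ \Bigl(\frac9{10}\eta-O(\eta^3)-o(1)\Bigr)\sqrt n .\]
A small enough $\eta$ gives the first statement.

We may take $c\le1$. If $n\ge s^2/c^2$ and no $s$ of the points are collinear, then every line has at most $\sqrt n$ points, and we find $s$ points in general position. Conversely, a square grid of side $\lfloor(s-1)/2\rfloor$ has neither $s$ collinear points nor $s$ points in general position. Hence $GP(s)=\Theta(s^2)$.
\end{proof}

\section{Concluding remarks}

$\bullet$ A factor of order $\sqrt{\log q}$ remains between Corollary~\ref{planes} and the lower bound $\sqrt{2q}$. By Theorem~\ref{sharp}, no argument that is valid for all Steiner systems can remove it. We do not know whether $PG(2,q)$ has complete arcs of size $O(\sqrt q)$.

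\medskip

$\bullet$ The weights in our process are nearly equal, but the proof relies on their small differences. It does not determine the final size of the greedy algorithm that picks an uncovered point uniformly at random. We expect the answer $(1+o(1))\sqrt{3q\log q}$ there as well.

\medskip

$\bullet$ Payne and Wood~\cite{PW} also conjectured that a point set as in Theorem~\ref{gp} can be partitioned into $O(\sqrt n)$ sets in general position. Our argument does not give this stronger statement.

\begin{thebibliography}{99}

\bibitem{BDF} D. Bartoli, A. A. Davydov, G. Faina, A. A. Kreshchuk, S. Marcugini, F. Pambianco, Upper bounds on the smallest size of a complete arc in $PG(2,q)$ under a certain probabilistic conjecture, Probl. Inf. Transm. 50 (2014), 320--339.

\bibitem{BFMP} D. Bartoli, G. Faina, S. Marcugini, F. Pambianco, A construction of small complete caps in projective spaces, J. Geom. 108 (2017), 215--246.

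\bibitem{CCMP} A. Cossidente, B. Csajb\'ok, G. Marino, F. Pavese, Small complete caps in $PG(4n+1,q)$, Bull. London Math. Soc. 55 (2023), 522--535.

\bibitem{DLMVY} A. Dhawan, L. Li, A. Methuku, M.-Q. Vo, K. Yuan, Random independent sets in uncrowded hypergraphs, arXiv:2610.08707.

\bibitem{ER} P. Erd\H{o}s, R. Rado, Intersection theorems for systems of sets, J. London Math. Soc. 35 (1960), 85--90.

\bibitem{ET} P. Erd\H{o}s, P. Tetali, Representations of integers as the sum of $k$ terms, Random Structures Algorithms 1 (1990), 245--261.

\bibitem{Fi} H. Finner, A generalization of H\"older's inequality and some probability inequalities, Ann. Probab. 20 (1992), 1893--1901.

\bibitem{Fr} D. A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975), 100--118.

\bibitem{FM} A. Frieze, D. Mubayi, Coloring simple hypergraphs, J. Combin. Theory Ser. B 103 (2013), 767--794.

\bibitem{vdG} S. van de Geer, Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes, Ann. Statist. 23 (1995), 1779--1801.

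\bibitem{G} W. T. Gowers, A geometric Ramsey problem, MathOverflow question 50928.

\bibitem{HS} P. Hajnal, E. Szemer\'edi, Two geometrical applications of the semi-random method, in New Trends in Intuitive Geometry, Springer, 2018, 189--199.

\bibitem{KV} J. H. Kim, V. H. Vu, Small complete arcs in projective planes, Combinatorica 23 (2003), 311--363.

\bibitem{KMV} A. Kostochka, D. Mubayi, J. Verstra\"ete, On independent sets in hypergraphs, Random Structures Algorithms 44 (2014), 224--239.

\bibitem{MS} A. Martinsson, R. Steiner, Random independent sets in triangle-free graphs, Forum Math. Sigma 13 (2025).

\bibitem{MR} M. Molloy, B. Reed, Graph Colouring and the Probabilistic Method, Springer, 2002.

\bibitem{N} Z. L. Nagy, Saturating sets in projective planes and hypergraph covers, Discrete Math. 341 (2018), 1078--1083.

\bibitem{PW} M. S. Payne, D. R. Wood, On the general position subset selection problem, SIAM J. Discrete Math. 27 (2013), 1727--1733.

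\bibitem{PR} K. Phelps, V. R\"odl, Steiner triple systems with minimum independence number, Ars Combin. 21 (1986), 167--172.

\bibitem{ST} E. Szemer\'edi, W. T. Trotter, Extremal problems in discrete geometry, Combinatorica 3 (1983), 381--392.

\bibitem{Sz} T. Sz\H{o}nyi, Small complete arcs in Galois planes, Geom. Dedicata 18 (1985), 161--172.

\bibitem{W} R. M. Wilson, An existence theory for pairwise balanced designs, III, J. Combin. Theory Ser. A 18 (1975), 71--79.

\bibitem{YZ} J. Yu, J. Zhang, Random independent sets in triangle-free and linear Berge-$C_4$-free hypergraphs, arXiv:2610.06499.

\end{thebibliography}
\end{document}
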